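\documentclass[reqno, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\newterm}{\textsf}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\nr}{\mathrm{nr}}

\numberwithin{equation}{section}

\title[Unramified Cohomology of Fano Manifolds]{Unramified Cohomology of Fano Manifolds from Fermat--Pfister Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth complex Fano hypersurfaces with nonzero unramified cohomology in any prescribed degree $n\geq 3$. More precisely, whenever $n\leq N\leq 2n-2$ and $d\geq n+2$, some smooth hypersurface of dimension $N$ and degree $d$ carries an unramified class of degree $n$ and order $d-1$. The hypersurfaces can be defined over $\Q$, and the class is the symbol of $n$ ratios of coordinates. Together with the theorem of Ottem and Rennemo in degree two, this determines all pairs $n<N$ for which some Fano $N$-fold has nonzero unramified cohomology in degree $n$.
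\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{CTO89}, Colliot-Th\'el\`ene and Ojanguren extended the invariant of Artin and Mumford \cite{AM72} to higher degrees, and so attached to every variety a sequence of obstructions to stable rationality.

\begin{definition}
Let $X$ be a smooth projective complex variety and let $\ell\geq 2$ be an integer. The \newterm{unramified cohomology} of $X$ in degree $n$ is the group
\[
H^n_{\nr}(X,\Z/\ell):=\bigcap_{D}\ker\Big(\partial_D: H^n(\CC(X),\Z/\ell)\to H^{n-1}(\CC(D),\Z/\ell)\Big),
\]
where $D$ runs over the prime divisors of $X$ and $\partial_D$ is the residue map in Galois cohomology.
\end{definition}

These groups are stable birational invariants, and they vanish on projective space when $n>0$; see \cite{CTO89, CT95}. Suppose that $X$ is rationally connected. Then the group in degree one is zero, and the group in degree two is the $\ell$-torsion of $H^3(X,\Z)$. Colliot-Th\'el\`ene and Voisin showed that the groups in degree three measure the failure of the integral Hodge conjecture in codimension two (Th\'eor\`eme 1.1 of \cite{CTV12}).

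Schreieder proved that every degree from $2$ to $N-1$ occurs in dimension $N$. Namely, for $2\leq n\leq N-1$ there is a smooth projective unirational $N$-fold with $H^n_{\nr}(X,\Z/2)\neq 0$ (Theorem 1.5 of \cite{Sch19}). As in the earlier examples, one first writes down a function field or a singular variety and then resolves, which gives no control over the anticanonical class.

Much less has been recorded for Fano manifolds. The specialization method \cite{Voi15, CTP16, Sch19} shows that many smooth Fano hypersurfaces are not stably rational, but the unramified class that it uses lives on a resolution of a singular limit. For the smooth hypersurfaces themselves, the known results are vanishing theorems. The Lefschetz theorem rules out degree two. Degree three is ruled out in all dimensions other than four \cite{CT15, CT19}, and also for cubic fourfolds (Theorem 18 of \cite{Voi07}). Even the existence of a Fano manifold with a nonzero class of degree two was a question of Beauville. It was answered by Ottem and Rennemo, who found one in each even dimension $N\geq 4$ \cite{OR24}.

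Two problems are left open by this work.
\begin{itemize}
\item Which of the pairs $(n,N)$ in Schreieder's range are realized by Fano manifolds?
\item Do smooth Fano hypersurfaces carry unramified classes in all degrees $n\geq 3$, and of all orders?
\end{itemize}
We solve the first problem and answer the second affirmatively.

\subsection{Results for Hypersurfaces}

Our main theorem is the following.

\begin{theorem}[= Theorem~\ref{thm: main}]\label{thm: intro main}
Let $n$, $N$, and $d$ be integers with
\[
n\geq 3,\qquad n\leq N\leq 2n-2,\qquad d\geq n+2.
\]
There is a smooth complex hypersurface $X\subset\PP^{N+1}$ of degree $d$, defined over $\Q$, such that
\[
H^n_{\nr}(X,\Z/\ell)
\]
contains an element of order $\ell$ for every divisor $\ell\geq2$ of $d-1$.
\end{theorem}

The hypersurface is Fano when $d\leq N+1$. Its equation is
\[
\sum_{i=0}^n x_i\lambda_i^{d-1}+\sum_{0\leq i<j<k\leq n}c_{ijk}\,x_ix_j^{d-2}x_k=g\cdot x_0\cdots x_n,
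\]
where $x_0,\ldots,x_n$ are some of the homogeneous coordinates, the $\lambda_i$ are linear forms, the $c_{ijk}$ are constants, and $g$ is a form of degree $d-n-1$. The class is the symbol $(x_1/x_0,\ldots,x_n/x_0)$.

The closest earlier work is that of Schreieder \cite{Sch19, Sch21}, and our proof owes three things to it. The first is the idea, which develops that of \cite{CTO89}, of making this symbol unramified by forcing a Pfister-like form to be isotropic over the coordinate hyperplanes. The second is the relation satisfied by his Fermat--Pfister forms (Lemma~\ref{lem: Fermat-Pfister}), which allows arbitrary $\ell$. The third is the idea of proving that the symbol is nonzero by degenerating to a variety which has a rational section over $\PP^n$.

Schreieder's hypersurfaces are singular, and the point here is that smoothness can be arranged. We build the Fermat--Pfister form on the successive ratios $x_{i+1}/x_i$. Up to $(d-1)$-th powers, its coefficients are then the alternating products $x_i$, $x_ix_j^{-1}x_k,\ldots$, and this list keeps its shape when a variable is deleted. Only the products of length one and three are needed, and they fit in degree $d$. The former make the hypersurface smooth where at most two of the $x_i$ are nonzero, and the latter remove the singular points which would remain elsewhere.

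\subsection{Results for Fano Manifolds}

By taking $N=n+1$ and $d=n+2$, we find that all of Schreieder's range is realized by Fano manifolds, with the one exception $(n,N)=(2,3)$.

\begin{corollary}[= Corollary~\ref{cor: all pairs}]\label{cor: intro pairs}
Let $1\leq n\leq N-1$. There is a complex Fano manifold $X$ of dimension $N$ with $H^n_{\nr}(X,\Z/\ell)\neq0$ for some $\ell$ if and only if $n\geq2$ and $N\geq4$.
\end{corollary}

The examples with $n=2$ are those of \cite{OR24}. We also obtain classes of every order.

\begin{corollary}[= Corollary~\ref{cor: all orders}]\label{cor: intro orders}
Let $n\geq3$ and $2\leq\ell\leq2n-2$, with $\ell\neq n$. Then some smooth Fano hypersurface $X$ has an element of order $\ell$ in $H^n_{\nr}(X,\Z/\ell)$. Moreover, every finite abelian group killed by $\ell$ embeds in $H^n_{\nr}(Y,\Z/\ell)$ for some Fano manifold $Y$.
\end{corollary}

We do not treat Fano manifolds in the top degree $n=N$, nor hypersurfaces with $N>2n-2$. For $n=3$ the bound on $N$ cannot be improved, since a smooth Fano hypersurface of dimension at least five has no nonzero unramified class of degree three \cite{CT15}.

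\subsection{Plan of Paper}

Section~\ref{sec: symbols} collects two facts about symbols, one which forces a symbol to vanish and one which prevents it from doing so. Section~\ref{sec: family} introduces our family of hypersurfaces and shows that its general member is smooth.

In Section~\ref{sec: classes}, we compute the residues and the order of the symbol. This yields Theorem~\ref{thm: intro main} and Corollaries~\ref{cor: intro pairs} and~\ref{cor: intro orders}. Section~\ref{sec: examples} writes out the extreme cases and the cases of small degree.

\section{Symbols in Galois Cohomology}\label{sec: symbols}

Throughout this section, $\ell\geq2$ is an integer and $L$ is a field containing $\CC$.

\subsection{Background on Symbols and Residues}

A reference for this material is \cite{CT95}. We identify $\mu_\ell$ with $\Z/\ell$ by means of $e^{2\pi i/\ell}$. An element $a\in L^\times$ then has a Kummer class $(a)\in H^1(L,\Z/\ell)=L^\times/(L^\times)^\ell$.

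\begin{definition}
The \newterm{symbol} of $a_1,\ldots,a_n\in L^\times$ is the cup product
\[
(a_1,\ldots,a_n):=(a_1)\cup\cdots\cup(a_n)\in H^n(L,\Z/\ell).
\]
The empty symbol is $1\in H^0(L,\Z/\ell)$.
\end{definition}

Symbols are multilinear and satisfy the Steinberg relation $(a,1-a)=0$. As $-1$ is an $\ell$-th power in $L$, we have $(-1)=0$ and
\begin{equation}\label{eq: alternating}
(a,a)=(a,-1)=0.
\end{equation}
Symbols are therefore alternating. In particular, a monomial change of the entries by a matrix in $\operatorname{GL}_n(\Z)$ changes a symbol at most by a sign.

Let $D$ be a prime divisor on a smooth complex variety $X$. Suppose that $a\in\CC(X)^\times$ and that $u_2,\ldots,u_n$ are units at the generic point of $D$. Then
\begin{equation}\label{eq: residue}
\partial_D(a,u_2,\ldots,u_n)=\pm\operatorname{ord}_D(a)\cdot(u_2|_D,\ldots,u_n|_D).
\end{equation}

We will also need the norm residue theorem of Rost and Voevodsky \cite{Voe11}. It states that the map from Milnor $K$-theory
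\begin{equation}\label{eq: norm residue}
K^M_n(L)/\ell\longrightarrow H^n(L,\Z/\ell),\qquad\{a_1,\ldots,a_n\}\mapsto(a_1,\ldots,a_n),
\end{equation}
is an isomorphism.

\subsection{Fermat--Pfister Forms}

The next definition and lemma are due to Schreieder \cite{Sch21}. We include the short proof, since we will use the case where many of the variables are zero.

\begin{definition}
Let $t_1,\ldots,t_r\in L^\times$, and put $t_S:=\prod_{a\in S}t_a$ for $S\subseteq\{1,\ldots,r\}$. The \newterm{Fermat--Pfister form} of $t_1,\ldots,t_r$ is the following form in $2^r$ variables $\xi=(\xi_S)$:
\[
P_r(\xi):=\sum_{S\subseteq\{1,\ldots,r\}}t_S\,\xi_S^\ell.
\]
\end{definition}

\begin{lemma}[Schreieder \cite{Sch21}]\label{lem: Fermat-Pfister}
Let $\xi$ be a nonzero vector with entries in $L$.
\begin{enumerate}
\item If $P_r(\xi)=0$, then $(t_1,\ldots,t_r)=0$.
\item If $P_r(\xi)\neq0$, then $(t_1,\ldots,t_r,P_r(\xi))=0$.
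\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$. For $r=0$, the element $P_0(\xi)$ is a nonzero $\ell$-th power, so both statements hold.

Let $r\geq1$ and set $\beta:=(t_1,\ldots,t_{r-1})$. We may assume that $\beta\neq0$. Write $\xi=(\xi',\xi'')$, so that
\[
P:=P_r(\xi)=a+t_rb,\qquad a:=P_{r-1}(\xi'),\qquad b:=P_{r-1}(\xi'').
\]
By (1) for $r-1$, the element $a$ vanishes only if $\xi'=0$, and $b$ vanishes only if $\xi''=0$. Thus they are not both zero. By (2) for $r-1$,
\begin{equation}\label{eq: induction}
\beta\cup(a)=0\ \text{ if }a\neq0,\qquad\beta\cup(b)=0\ \text{ if }b\neq0.
\end{equation}

If $P=0$, then $a$ and $b$ are both nonzero and $t_r=-a/b$. Hence $\beta\cup(t_r)=0$ by \eqref{eq: induction}, which proves (1).

Suppose that $P\neq0$. If $b=0$ or $a=0$, then $(P)=(a)$ or $(P)=(t_r)+(b)$, and (2) follows from \eqref{eq: alternating} and \eqref{eq: induction}. Otherwise,
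\begin{align*}
0&=\beta\cup(a/P,\ t_rb/P)\\
&=\beta\cup(1/P,\ t_r/P)\\
&=\beta\cup(t_r,P).
\end{align*}
Here the first equality is the Steinberg relation, the second uses \eqref{eq: induction}, and the third holds because symbols are alternating.
\end{proof}

\subsection{Detecting Symbols with Valuations}

By a valuation we mean a Krull valuation, of any rank. The following criterion is standard.

\begin{lemma}\label{lem: valuation}
Let $w:L^\times\to\Gamma$ be a valuation and let $a_1,\ldots,a_n\in L^\times$. Assume that some group homomorphism $\pi:\Gamma\to\Z^n$ sends $w(a_1),\ldots,w(a_n)$ to the standard basis. Then $(a_1,\ldots,a_n)$ has order $\ell$ in $H^n(L,\Z/\ell)$.
\end{lemma}

\begin{proof}
Consider the multilinear map
\[
(L^\times)^n\to\Z,\qquad(b_1,\ldots,b_n)\mapsto\det\big(\pi w(b_1),\ldots,\pi w(b_n)\big).
\]
For $b\neq0,1$, either one of $w(b)$ and $w(1-b)$ is zero, or the two are equal. Hence the map respects the Steinberg relation and defines a homomorphism $K^M_n(L)\to\Z$. It sends $\{a_1,\ldots,a_n\}$ to $1$, so this element has order $\ell$ in $K_n^M(L)/\ell$. Now apply \eqref{eq: norm residue}.
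\end{proof}

\section{A Family of Smooth Hypersurfaces}\label{sec: family}

In this section, we set up the hypersurfaces which appear in Theorem~\ref{thm: intro main} and prove that the general one is smooth.

\subsection{The Equations}

Fix integers $n\geq3$, $N\geq n$, and $d\geq n+2$. Denote the homogeneous coordinates on $\PP^{N+1}$ by
\[
x_0,\ldots,x_n,\ y_0,\ldots,y_{N-n}.
\]
Let $\mathcal P$ be the complex affine space of triples $(\lambda,c,g)$, where
\begin{itemize}
\item $\lambda=(\lambda_0,\ldots,\lambda_n)$ is a tuple of linear forms on $\PP^{N+1}$,
\item $c=(c_{ijk})$ is a tuple of constants indexed by $0\leq i<j<k\leq n$, and
\item $g$ is a form of degree $d-n-1\geq 1$ on $\PP^{N+1}$.
\end{itemize}
The coordinates on $\mathcal P$ are the $c_{ijk}$ and the coefficients of the $\lambda_i$ and of $g$. To a point of $\mathcal P$ we attach two forms of degree $d$:
\begin{align}
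G&:=\sum_{0\leq i<j<k\leq n}c_{ijk}\,x_ix_j^{d-2}x_k-g\cdot x_0\cdots x_n,\label{eq: G}\\
F&:=\sum_{i=0}^nx_i\lambda_i^{d-1}+G.\label{eq: F}
\end{align}

\begin{definition}
Let $\mathcal U\subseteq\mathcal P$ be the set of points for which all $c_{ijk}$ are nonzero and $F$ defines a smooth hypersurface $X=Z(F)\subset\PP^{N+1}$.
\end{definition}

The set $\mathcal U$ is Zariski open and defined over $\Q$, as it is given by the nonvanishing of the $c_{ijk}$ and of the discriminant of $F$.

\subsection{Smoothness}

The upper bound on $N$ is used only in the following proposition.

\begin{proposition}\label{prop: smooth}
If $N\leq2n-2$, then $\mathcal U$ is nonempty.
\end{proposition}

\begin{proof}
For $R\subseteq\{0,\ldots,n\}$, consider the stratum
\[
T_R:=\{p\in\PP^{N+1}\ |\ x_i(p)\neq0\text{ if and only if }i\in R\}.
\]
It is smooth of dimension $N-n+|R|$. If $|R|\geq3$, then some monomial $x_ix_j^{d-2}x_k$ with $i<j<k$ vanishes nowhere on $T_R$. Hence the linear system \eqref{eq: G} has no base points on $T_R$. By Bertini's theorem, we can fix $(c,g)$, with all $c_{ijk}$ nonzero, such that
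\begin{equation}\label{eq: Bertini}
G|_{T_R}\text{ has nonzero $1$-jet at every point of }T_R\text{ whenever }|R|\geq3.
\end{equation}

Let $\Lambda$ be the vector space of tuples $\lambda$. Let $W\subseteq\PP^{N+1}\times\Lambda$ be the set of pairs $(p,\lambda)$ such that $F$ and $dF$ vanish at $p$. It suffices to prove that $\dim W<\dim\Lambda$. We cut $W$ into finitely many locally closed pieces and bound their fibers over $\PP^{N+1}$. To do so, we fix $p\in T_R$ and represent it by a vector, which we also call $p$.

\emph{Case 1: $\lambda_j(p)\neq0$ for some $j\in R$.} Fix the forms $\lambda_i$ with $i\neq j$, and write $F=x_j\lambda_j^{d-1}+H$. The equation $F(p)=0$ leaves finitely many values for $\lambda_j(p)$. For each nonzero such value, the equation
\[
0=dF(p)=\lambda_j(p)^{d-1}\,dx_j+(d-1)\,x_j(p)\,\lambda_j(p)^{d-2}\,d\lambda_j+dH(p)
\]
determines $d\lambda_j$, and hence the linear form $\lambda_j$. So the fibers of this piece have codimension at least $N+2$ in $\Lambda$, while $p$ moves in dimension at most $N+1$.

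\emph{Case 2: $\lambda_j(p)=0$ for all $j\in R$, and $|R|\geq3$.} On $T_R$, the term $x_i\lambda_i^{d-1}$ is identically zero if $i\notin R$, and it vanishes to order at least two at $p$ if $i\in R$. Thus $F|_{T_R}$ and $G|_{T_R}$ have the same $1$-jet at $p$. By \eqref{eq: Bertini}, this piece of $W$ is empty.

\emph{Case 3: $\lambda_j(p)=0$ for all $j\in R$, and $|R|\leq2$.} We have $x_j(p)\lambda_j(p)^{d-2}=0$ for every $j\in\{0,\ldots,n\}$. Therefore, for $0\leq i\leq n$,
\[
0=\frac{\partial F}{\partial x_i}(p)=\lambda_i(p)^{d-1}+\frac{\partial G}{\partial x_i}(p).
\]
As $G$ is fixed, each of the $n+1$ numbers $\lambda_i(p)$ lies in a finite set. So the fibers of this piece have codimension at least $n+1$ in $\Lambda$, while
\[
\dim T_R\leq N-n+2\leq n.
\]

In all three cases, the piece has dimension less than $\dim\Lambda$.
\end{proof}

\section{Unramified Classes on Smooth Hypersurfaces}\label{sec: classes}

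We keep the notation of Section~\ref{sec: family} and fix a divisor $\ell\geq2$ of $d-1$. For the hypersurface $X$ given by a point of $\mathcal U$, set
\[
\alpha:=\left(\frac{x_1}{x_0},\ldots,\frac{x_n}{x_0}\right)\in H^n(\CC(X),\Z/\ell).
\]

\subsection{Residues of the Symbol}

\begin{proposition}\label{prop: unramified}
For every point of $\mathcal U$, the class $\alpha$ lies in $H^n_{\nr}(X,\Z/\ell)$.
\end{proposition}

\begin{proof}
Since $X$ is a smooth hypersurface of dimension at least three, its Picard group is generated by $\mathcal O_X(1)$. Hence each $D_i:=X\cap Z(x_i)$ is a reduced and irreducible divisor. These divisors are distinct. Indeed, if $D_i=D_j$ with $i\neq j$, then $x_i/x_j$ is constant on $X$, and $X$ lies in a hyperplane.

By \eqref{eq: residue}, the residue of $\alpha$ vanishes along all prime divisors other than the $D_i$. Fix $i$, and let $z_1,\ldots,z_n$ be the coordinates $x_j$ with $j\neq i$, listed in increasing order of $j$. Put
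\[
t_a:=z_{a+1}/z_a,\qquad1\leq a\leq n-1.
\]
These functions are units at the generic point of $D_i$. The two lists
\[
x_1/x_0,\ldots,x_n/x_0\qquad\text{and}\qquad x_i/z_1,\ t_1,\ldots,t_{n-1}
\]
are both bases of the group of Laurent monomials of degree zero in $x_0,\ldots,x_n$. Thus $\alpha=\pm(x_i/z_1,t_1,\ldots,t_{n-1})$, and \eqref{eq: residue} gives
\begin{equation}\label{eq: residue of alpha}
\partial_{D_i}\alpha=\pm(t_1,\ldots,t_{n-1})\in H^{n-1}(\CC(D_i),\Z/\ell).
\end{equation}

We now read the equation $F/z_1^d=0$ in the field $\CC(D_i)$. The summands of \eqref{eq: G} and \eqref{eq: F} which are written with a factor $x_i$ drop out, and among them is $g\cdot x_0\cdots x_n$. There remains one summand for each $1\leq a\leq n$, of the form
\[
\frac{z_a\,\mu^{d-1}}{z_1^d}=t_1\cdots t_{a-1}\cdot\left(\frac{\mu}{z_1}\right)^{d-1}
\]
with $\mu$ one of the $\lambda_j$, and one summand for each $1\leq a<b<e\leq n$, of the form
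\[
\frac{\gamma\, z_az_b^{d-2}z_e}{z_1^d}=t_1\cdots t_{a-1}\cdot t_b\cdots t_{e-1}\cdot\gamma\left(\frac{z_b}{z_1}\right)^{d-1}
\]
with $\gamma\in\CC^\times$ one of the entries of $c$. As $\ell$ divides $d-1$ and $\gamma$ is an $\ell$-th power, each summand is $t_S\,\xi_S^\ell$ for some $\xi_S\in\CC(D_i)$, where
\[
S=\{1,\ldots,a-1\}\qquad\text{or}\qquad S=\{1,\ldots,a-1\}\cup\{b,\ldots,e-1\}.
\]

No set $S$ occurs twice. Indeed, $a$ is the least positive integer outside $S$, and the rest of $S$ is either empty or determines $b$ and $e$. Put $\xi_S:=0$ for the sets which do not occur. The equation then says that
\[
P_{n-1}(\xi)=0.
\]
Since $n\geq3$, there is a summand of the second kind, and it is nonzero. Hence $\xi\neq0$. By Lemma~\ref{lem: Fermat-Pfister}(1), the residue \eqref{eq: residue of alpha} vanishes.
\end{proof}

\subsection{The Order of the Symbol}

Let $o\in\mathcal P$ be the point given by
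\[
\lambda=(x_0,0,\ldots,0),\qquad c=0,\qquad g=x_0^{d-n-2}y_0.
\]
Its coordinates are integers, and its form is
\[
F_o=x_0^d-x_0^{d-n-1}y_0\,x_1\cdots x_n.
\]

\begin{definition}
A point of $\mathcal P$ \newterm{specializes to $o$} if there is a valuation $v$ of $\CC$ such that each of its coordinates is congruent to the corresponding coordinate of $o$ modulo the maximal ideal of $v$.
\end{definition}

\begin{proposition}\label{prop: order}
If a point of $\mathcal U$ specializes to $o$, then $\alpha$ has order $\ell$.
\end{proposition}

\begin{proof}
Let $v$ be a valuation as in the definition, with value group $\Gamma_v$. The coefficients of $F$ are polynomials over $\Z$ in the coordinates of $\mathcal P$. Hence all coefficients of $F-F_o$ lie in the maximal ideal of $v$.

Let $L:=\CC(s_1,\ldots,s_N)$ be a rational function field. Order the group $\Gamma:=\Gamma_v\times\Z^N$ lexicographically, with the factor $\Gamma_v$ first. The formula
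\[
w\Big(\sum_\nu a_\nu s^\nu\Big):=\min_{a_\nu\neq0}\big(v(a_\nu),\nu\big)
\]
on nonzero Laurent polynomials defines a valuation $w:L^\times\to\Gamma$. It extends to the henselization $L^h$ with the same value group; see Chapter 5 of \cite{EP05}.

Consider the polynomial
\[
Q(T):=F\Big(1,\ s_1,\ldots,s_n,\ \frac{T}{s_1\cdots s_n},\ s_{n+1},\ldots,s_N\Big)\in L[T].
\]
The same substitution turns $F_o$ into $1-T$. Each coefficient of $Q(T)-(1-T)$ is therefore a Laurent polynomial in the $s_j$ whose coefficients lie in the maximal ideal of $v$. By our choice of order, it lies in the maximal ideal of $w$. So $Q$ is integral for $w$ and reduces to $1-T$. By Hensel's lemma, the simple root $1$ of the reduction lifts to a root $\theta\in L^h$ of $Q$.

Setting $T=\theta$ gives an $L^h$-point of $X$ in the chart $x_0=1$. Its coordinates include the $N=\dim X$ algebraically independent elements $s_1,\ldots,s_N$, so it maps to the generic point of $X$. We obtain an embedding of fields
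\[
\CC(X)\hookrightarrow L^h,\qquad x_j/x_0\mapsto s_j\quad(1\leq j\leq n).
\]
Restrict $w$ to $\CC(X)$, and let $\pi:\Gamma\to\Z^n$ be the projection onto the first $n$ coordinates of $\Z^N$. Then $\pi$ sends $w(x_1/x_0),\ldots,w(x_n/x_0)$ to the standard basis, and Lemma~\ref{lem: valuation} applies.
\end{proof}

We can now assemble the main result.

\begin{theorem}\label{thm: main}
Let $n\geq3$, $n\leq N\leq2n-2$, and $d\geq n+2$. Let $X\subset\PP^{N+1}$ be the hypersurface \eqref{eq: F} given by a point of $\mathcal P$ whose coordinates are algebraically independent over $\Q$. Then $X$ is smooth and, for every divisor $\ell\geq2$ of $d-1$, the symbol $\alpha$ is an element of order $\ell$ in
\[
H^n_{\nr}(X,\Z/\ell).
\]
The same is true for a Zariski dense set of points of $\math{P}$ with integer coordinates.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop: unramified} and~\ref{prop: order}, the conclusion holds at every point which lies in $\mathcal U$ and specializes to $o$.

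By Proposition~\ref{prop: smooth}, the set $\mathcal U$ is a nonempty open set defined over $\Q$. Hence it contains every point with algebraically independent coordinates. These coordinates generate a polynomial ring $A\subset\CC$ over $\Q$. Let $\mathfrak m\subset A$ be the maximal ideal corresponding to $o$. By Chevalley's extension theorem (Theorem 3.1.1 of \cite{EP05}), there is a valuation ring of $\CC$ which contains $A$ and whose maximal ideal meets $A$ in $\mathfrak m$. So the point specializes to $o$.

For the last statement, choose a prime number $p$ and extend the $p$-adic valuation from $\Q$ to $\CC$. Every integer point of $\mathcal P$ which is congruent to $o$ modulo $p$ then specializes to $o$. Such points are Zariski dense in $\mathcal P$, and hence so are those among them which lie in $\mathcal U$.
\end{proof}

\subsection{Application to Fano Manifolds}

By adjunction, the hypersurface $X$ in Theorem~\ref{thm: main} is Fano exactly when $d\leq N+1$.

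\begin{corollary}\label{cor: all pairs}
Let $1\leq n\leq N-1$. There is a complex Fano manifold $X$ of dimension $N$ with $H^n_{\nr}(X,\Z/\ell)\neq0$ for some $\ell$ if and only if $n\geq2$ and $N\geq4$.
\end{corollary}

\begin{proof}
Let $X$ be a Fano manifold. It is simply connected, so $H^1_{\nr}(X,\Z/\ell)=H^1(X,\Z/\ell)=0$. The group $H^2_{\nr}(X,\Z/\ell)$ is the $\ell$-torsion of the Brauer group. Since $H^2(X,\mathcal O_X)=0$, this is the $\ell$-torsion of $H^3(X,\Z)$. By the classification of Fano threefolds, it vanishes when $N=3$; see the introduction of \cite{OR24}. This shows that the conditions are necessary.

For sufficiency, note that a product with a projective space preserves both the Fano property and unramified cohomology. So it is enough to treat the smallest $N$ allowed for each $n$. For $n=2$, Theorem 1.1 of \cite{OR24} provides a Fano fourfold with $H^3(X,\Z)=\Z/2$. For $n\geq3$, we have $n+1\leq2n-2$. Hence Theorem~\ref{thm: main} applies with $N=n+1$ and $d=n+2$, and the resulting hypersurface is Fano.
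\end{proof}

\begin{corollary}\label{cor: all orders}
Let $n\geq3$ and $2\leq\ell\leq2n-2$, with $\ell\neq n$. Then some smooth Fano hypersurface $X$ has an element of order $\ell$ in $H^n_{\nr}(X,\Z/\ell)$. Moreover, every finite abelian group killed by $\ell$ embeds in $H^n_{\nr}(Y,\Z/\ell)$ for some Fano manifold $Y$.
\end{corollary}

\begin{proof}
The interval $[n+1,2n-2]$ contains a multiple $N$ of $\ell$. For $\ell\leq n-2$, this is because it contains $n-2$ consecutive integers. For $\ell=n-1$ take $N=2n-2$, and for $\ell\geq n+1$ take $N=\ell$. Theorem~\ref{thm: main} with $d=N+1$ gives the hypersurface $X$.

Let $Y:=X^r$, with projections $p_1,\ldots,p_r$. Let $\iota_j:X\to Y$ be the identity on the $j$-th factor and constant on the others. Unramified cohomology is contravariant for all morphisms of smooth projective varieties \cite{CT95}, and it vanishes in positive degree on a point. Hence $\iota_j^*p_i^*\alpha=\delta_{ij}\alpha$, and the classes $p_i^*\alpha$ generate a copy of $(\Z/\ell)^r$. Any finite abelian group killed by $\ell$ embeds in this group when $r$ is large.
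\end{proof}

\section{Examples}\label{sec: examples}

\subsection{Degree $N+1$ Hypersurfaces of Dimension $N$}

Let $N\geq4$, and take $n=N-1$ and $d=N+1$. The form $g$ is then linear, and the equation becomes
\[
\sum_{i=0}^{N-1}x_i\lambda_i^{N}+\sum_{0\leq i<j<k\leq N-1}c_{ijk}\,x_ix_j^{N-1}x_k=g\cdot x_0\cdots x_{N-1}.
\]
Theorem~\ref{thm: main} gives smooth Fano $N$-folds of index one, defined over $\Q$, with
\[
\Z/N\subseteq H^{N-1}_{\nr}(X,\Z/N).
\]
The function field of a complex variety $Z$ has no Galois cohomology with finite coefficients in degrees above $\dim Z$. Hence these hypersurfaces are not stably birational to any variety of dimension at most $N-2$.

\begin{remark}
The construction breaks down for $n=2$ and $N=3$, as it must by the Lefschetz theorem. In Case 3 of the proof of Proposition~\ref{prop: smooth}, one would then impose only three conditions along a stratum of dimension three.
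\end{remark}

\subsection{Hypersurfaces of Large Index}

At the other end of the range, take $N=2n-2$ and $d=n+2$. We obtain smooth hypersurfaces of degree $N/2+3$, and so of Fano index $n-2$, with
\[
\Z/(n+1)\subseteq H^n_{\nr}(X,\Z/(n+1)).
\]
Thus Fano manifolds of Picard number one and arbitrarily large index can have nonzero unramified cohomology.

\subsection{Classes of Degree at Most Five}

The Fano hypersurfaces that Theorem~\ref{thm: main} provides for $n\leq5$ are listed below.

\begin{center}
\begin{tabular}{c|c|c|c}
Degree $n$ of $\alpha$ & Degree $d$ of $X$ & Dimension $N$ & Order of $\alpha$\\ \hline
$3$ & $5$ & $4$ & $4$\\
$4$ & $6$ & $5,6$ & $5$\\
$4$ & $7$ & $6$ & $6$\\
$5$ & $7$ & $6,7,8$ & $6$\\
$5$ & $8$ & $7,8$ & $7$\\
$5$ & $9$ & $8$ & $8$
\end{tabular}
\end{center}

\begin{remark}
The first row has an interpretation in terms of cycles. By Th\'eor\`eme 1.1 of \cite{CTV12}, if $CH_0(X)$ is supported on a surface, then the group of integral Hodge classes of degree four modulo algebraic classes is the union of the groups $H^3_{\nr}(X,\Z/\ell)$. This applies to Fano manifolds. For the fourfolds in the first row, that group therefore contains an element of order four.
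\end{remark}

\end{document}
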